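\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sh}{^{\mathrm{Sh}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\dpr}{\operatorname{dp-rk}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\bar}{\overline}

\begin{document}

\title{On Pillay's conjecture without o-minimality}
\author{Claude}
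\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an arbitrary NIP theory. Let $G$ be a strongly dependent definable group, for instance one of finite dp-rank. We prove that: (i) $G/G^{00}$ is a compact real Lie group modulo a profinite normal subgroup, and its dimension is at most the dp-rank of $G$; (ii) every Lie quotient of $G/G^{00}$ is the image of a compact Lie group which is interpretable in the Shelah expansion and whose full induced structure is o-minimal; (iii) if the dimension equals the dp-rank, then $G$ is compactly dominated. Thus o-minimality, the hypothesis of Pillay's conjecture, reappears as a conclusion. Along the way we answer a question of Walsberg on compact Lie groups, and show that the Shelah expansion interprets the real field whenever an NIP group has non-abelian $G^0/G^{00}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

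Our setting is a complete theory $T$ without the independence property (NIP), a monster model $\MM$ of $T$, and a group $G$ definable in $\MM$. Background on NIP theories can be found in \cite{Si}. By a theorem of Shelah \cite{Sh08}, $G$ has a smallest type-definable subgroup $G^{00}$ of bounded index, and
$$K=G/G^{00}$$
is a compact group in the logic topology. We write $\pi:G\to K$ for the quotient map. We want to know which compact groups arise in this way, and what geometry the definable sets of $\MM$ induce on them.

For o-minimal $T$ the expected answer was formulated by Pillay \cite{Pi04}, in analogy with Hilbert's fifth problem: $K$ should be a Lie group, with $\dim K=\dim G$ when $G$ is definably compact. That $K$ is a Lie group was shown in \cite{BOPP}. The equality of dimensions was obtained over real closed fields in \cite{HPP}, using the torsion count of \cite{EO}, over ordered groups in \cite{ES} and \cite{Pe}, and in all o-minimal structures by Edmundo, Mamino, Prelli, Ramakrishnan and Terzo \cite{EMPRT}. Over real closed fields, Hrushovski and Pillay \cite[Section 8]{HP} went on to study the structure induced on $K$ by the Shelah expansion $\MM\Sh$, the expansion of $\MM$ by all externally definable sets. They found that it is again built from o-minimal structures, and used this in their work on compact domination.

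Outside o-minimality the following was known.
\begin{itemize}
\item[(i)] Following a suggestion of Pillay, Hrushovski \cite{Hr} proved that the quotient of $K$ attached to a single formula is finite-dimensional, provided $G$ carries an invariant definable measure. He raised the possibility that such groups always come from the real and $p$-adic fields. Stonestrom \cite{St} has obtained dimension bounds for local quotients and Ellis groups in terms of VC-codensity, without a measure.
\item[(ii)] On the real line, a dp-minimal expansion of $(\RR,+,<)$ is o-minimal \cite{Si11}, and a strongly dependent expansion by closed sets is o-minimal on bounded intervals \cite{Wa}.
\item[(iii)] Walsberg \cite[Section 14]{Wa} deduced that the structure induced on $K$ is o-minimal if $T$ is strongly dependent, $G$ is definably amenable and $K$ is assumed to be a simple centreless Lie group.
\end{itemize}
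In (iii) the pure group $K$ already interprets the real field \cite{NP}, which reduces the problem to (ii). In general there is no field, no order and no definable curve to start from. Walsberg asked whether every strongly dependent, strongly noiseless expansion of a compact Lie group which defines a basis for the topology is interpretable in a finite disjoint union of o-minimal expansions of $(\RR,<)$.

We answer this question positively, and we describe $K$ for every strongly dependent $G$, with no assumption on $K$ and no invariant measure. This covers all groups of finite dp-rank, and so all groups definable in weakly o-minimal, $P$-minimal or $C$-minimal theories.

Two definitions are needed. A group $L$ is \emph{interpreted via} a surjection $\rho:G\to L$ if the relation $\rho(a)\rho(b)=\rho(c)$ is definable in $\MM\Sh$; the map $\rho$ need not be a homomorphism. A set $L$ definable in a structure $\cN$ is \emph{o-minimal in $\cN$} if it is finite or admits a definable injection into a power of a definable linear order $R\simeq(\RR,<)$ all of whose $\cN$-definable subsets are finite unions of points and intervals. In that case $L$, together with all its $\cN$-definable relations, is definable in an o-minimal expansion of $(\RR,<)$.

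\begin{thm}[Structure Theorem]\label{thm main}
Let $G$ be a strongly dependent group definable in an NIP theory. There are a compact group $\tK$, a surjection $\rho:G\to\tK$ and a continuous epimorphism $f:\tK\to G/G^{00}$ with $f\circ\rho=\pi$, such that:
\begin{enumerate}
\item[(a)] the dimension of $\tK$ is finite and at most $\dpr(G)$;
\item[(b)] every neighbourhood of $1$ in $\tK$ contains a closed normal subgroup $N$ such that $\tK/N$ is a Lie group, is interpreted via $\rho$ modulo $N$, and is o-minimal in $\MM\Sh$;
\item[(c)] if $G$ is definably amenable, then $\tK=G/G^{00}$ and $\rho=\pi$.
\end{enumerate}
\end{thm}

Recall that $G$ is \emph{compactly dominated} if for every definable $X\subseteq G$ the set $\pi(X)\cap\pi(G\setminus X)$ has Haar measure zero. The Structure Theorem leads to the following form of Pillay's conjecture.

\begin{thm}\label{thm pillay}
Let $G$ be a strongly dependent group definable in an NIP theory. Then:
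\begin{enumerate}
\item $G/G^{00}$ has a profinite normal subgroup whose quotient is a compact real Lie group.
\item $\dim(G/G^{00})\leq\dpr(G)$.
\item If $\dim(G/G^{00})=\dpr(G)$, then $G$ is compactly dominated.
\end{enumerate}
\end{thm}

In o-minimal structures dp-rank is dimension, so by \cite{EMPRT} the bound in (2) is attained by all definably compact groups. We neither use nor reprove that result. The profinite subgroup in (1) cannot be avoided, and strong dependence cannot be dropped from Theorem \ref{thm main}; see Example \ref{expl sharp}.

The proof of Theorem \ref{thm main} has two independent halves, which meet in the following notion. We call a compact metrizable group $C$, definable in a structure $\cN$, \emph{tame} if:
\begin{itemize}
\item[(T1)] some definable family of open sets is a base of neighbourhoods of $1$;
\item[(T2)] if $D\subseteq F\subseteq C$ are definable and $F$ is closed, then the boundary of $D$ in $F$ is nowhere dense in $F$.
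\end{itemize}
Condition (T2) is a consequence of strong noiselessness. The first half is then:

\begin{thm}\label{thm tame}
Let $C$ be a tame, strongly dependent compact group definable in a structure $\cN$. Every neighbourhood of $1$ contains a definable profinite normal subgroup $P$ such that $C/P$ is a Lie group and is o-minimal in $\cN$. In particular, if $C$ is a Lie group, then $C$ is o-minimal in $\cN$.
\end{thm}

The last sentence answers Walsberg's question. There are three difficulties in the proof, which occupies Section \ref{sec tame}.

(i) A definable set may mix real and $p$-adic directions. To separate them we show that products of totally disconnected closed definable sets stay totally disconnected, so that all these sets are absorbed by one profinite subgroup.

(ii) An order has to be found. Minimal infinite closed definable sets in the quotient turn out to be regular curves in the sense of Menger, so they contain arcs. We show that a subarc and its order are definable.

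(iii) The arcs have to fill the group. This follows from a chain condition, by an argument in the spirit of Zilber's indecomposability theorem.

The second half, Theorem \ref{thm interp}, holds for every NIP group. It says that $K$ is the image of an inverse limit $\tK$ of tame groups, each interpreted via a surjection from $G$ itself. We build $\tK$ from the Ellis group, whose map onto $K$ is studied in \cite{KP}. The main difficulty is (T1), since small neighbourhoods must be cut out by a bounded number of translates of a few sets. For this we use a theorem from learning theory \cite{CCT}, which was brought into model theory in \cite{BKS}. A by-product is:

\begin{cor}\label{cor field}
Let $G$ be a group definable in an NIP theory. If the identity component $G^0/G^{00}$ of $K$ is not abelian, then $\MM\Sh$ interprets the field of real numbers.
\end{cor}

\section{Preliminaries}\label{sec prelim}

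This section fixes our conventions and contains two lemmas which link topology with NIP and with dp-rank. ``Definable'' allows parameters and imaginary sorts. We assume that $G$ is defined over $\emptyset$. The dimension of a compact group is the supremum of the dimensions of its Lie quotients. For compact groups we refer to \cite{HM}.

\subsection{Externally definable sets and compact quotients}\label{sub ext}

Let $M$ be a model of $T$. A set $S\subseteq M^k$ is \emph{externally definable by} a formula $\varphi(x,y)$ if on each finite subset of $M^k$ it agrees with some instance of $\varphi$. Equivalently, it is the trace on $M^k$ of $\varphi(x,c)$ for some $c$ in an elementary extension. The structure $M\Sh$ has a predicate for each externally definable set.

\begin{fact}[\cite{Sh09}]\label{fact shelah}
Every set definable in $M\Sh$ is externally definable in $M$, and $M\Sh$ is NIP.
\end{fact}

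\begin{nrmk}\label{rmk monster}
We take $\MM$ to be a special model whose cardinality is a strong limit of large cofinality. By the existence and uniqueness of special models \cite[Section 10.4]{Ho}, if $M\prec\MM$ is small, then $\MM$ expands to a monster model $\MM'\succ M\Sh$. We write $S'$ for the interpretation in $\MM'$ of a set $S$ definable in $M\Sh$. If $S$ is externally definable in $M$ by $\varphi$, then $S'$ is externally definable in $\MM$ by $\varphi$, because this property is expressed by a set of first order sentences.
\end{nrmk}

A map from a definable set in a monster model to a small compact Hausdorff space is \emph{logic-continuous} if preimages of closed sets are type-definable. By saturation, such a map sends definable sets to closed sets. The map $\pi$ is logic-continuous. Moreover, for any small model $M$, the preimages under $\pi$ of two disjoint closed sets are separated by an $M$-definable set. In particular $\mathrm{Aut}(\MM/M)$ preserves each fibre of $\pi$.

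The next lemma is essentially Walsberg's \cite[Theorem B]{Wa}. We include a proof, since we need it before any topology is known to be definable.

\begin{lem}\label{lem noiseless}
Let $\rho:X\to C$ be a logic-continuous surjection, in a monster model of an NIP theory. Let $D\subseteq F\subseteq C$, with $F$ closed and $\rho^{-1}(D)$ externally definable. Then the boundary of $D$ in $F$ is nowhere dense in $F$.
\end{lem}

\begin{proof}
Otherwise there is a nonempty closed $F_0\subseteq F$ in which both $F_0\cap D$ and $F_0\setminus D$ are dense. Let $\rho^{-1}(D)$ be the trace of $\varphi(x,c)$. We construct $c_1,c_2,\dots$ such that for every $m$ and $\eta\in\{0,1\}^m$, the image of the subset $X_\eta$ of $X$ defined by $\bigwedge_{i\leq m}\varphi(x,c_i)^{\eta(i)}$ contains $F_0$. This contradicts NIP.

Given $c_1,\dots,c_m$, choose a point of $X_\eta\cap\rho^{-1}(y)$ for each $\eta$ and each $y\in F_0$. Let $c_{m+1}$ realize the type of $c$ over this small set of points. Then $\rho(X_{\eta1})\supseteq F_0\cap D$ and $\rho(X_{\eta0})\supseteq F_0\setminus D$. Both images are closed, so both contain $F_0$.
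\end{proof}

\begin{fact}[{\cite[Section 5]{HP}, \cite[Section 8.3]{Si}}]\label{fact amenable}
The group $G$ is definably amenable if and only if there are a global type $p$ in $G$ and a small model over which all left translates of $p$ are invariant. The left stabilizer of any such $p$ is $G^{00}$.
\end{fact}

After a translation, such a $p$ concentrates on $G^{00}$.

\subsection{Patterns from nowhere dense sets}\label{sub patterns}

Formulas $\varphi_1(x,y_1),\dots,\varphi_m(x,y_m)$ form a \emph{pattern of depth $m$} on a definable set $X$ if for every $r$ there are instances $D_{i,1},\dots,D_{i,r}$ of $\varphi_i$ and points $a_\eta\in X$, for $\eta\in\{1,\dots,r\}^m$, with
$$a_\eta\in D_{i,j}\iff j=\eta(i).$$
These are the usual ict-patterns. The supremum of their depths is $\dpr(X)\in\mathbb N\cup\{\infty\}$. The set $X$ is \emph{strongly dependent} if there is no infinite sequence of formulas all of whose finite initial segments form patterns on $X$. Patterns pull back along definable surjections. By Fact \ref{fact shelah}, a pattern on $G$ in $\MM\Sh$ yields one in $T$, formula by formula. Hence a group interpreted via a surjection from $G$ has dp-rank at most $\dpr(G)$, and it is strongly dependent if $G$ is.

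\begin{lem}\label{lem chain}
Let $F_0,\dots,F_m$ be closed subsets of a compact Hausdorff space. Let $O$ be an open set meeting $F_0$, such that $F_i\cap O$ is a nowhere dense subset of $F_{i+1}$ for $i<m$. For $i<m$ let $\cO_i$ be a base of open neighbourhoods of the set $F_i$. Then for every $r$ there are sets $D_{i,j}$, for $i<m$ and $1\leq j\leq r$, such that:
\begin{enumerate}
\item $D_{i,1},\dots,D_{i,r}$ are pairwise disjoint, and each is a difference of two members of $\cO_i$;
\item $O\cap\bigcap_{i<m}D_{i,\eta(i)}\neq\emptyset$ for every $\eta\in\{1,\dots,r\}^m$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction on $i$ we also construct, for $\eta\in\{1,\dots,r\}^i$, an open set $O_\eta\subseteq O\cap\bigcap_{l<i}D_{l,\eta(l)}$ which meets $F_i$. Start with $O_\emptyset=O$.

At stage $i$ take any $V_1\in\cO_i$. Given $V_j$, the open set $O_\eta\cap V_j$ meets $F_i\cap O$, so it contains a point $a_{\eta j}$ of $F_{i+1}\setminus F_i$. Choose $V_{j+1}\in\cO_i$ whose closure lies in $V_j$ and avoids these finitely many points. Put $D_{i,j}=V_j\setminus V_{j+1}$ and $O_{\eta j}=(O_\eta\cap V_j)\setminus\bar{V_{j+1}}$. The latter set contains $a_{\eta j}$, so it meets $F_{i+1}$.
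\end{proof}

\section{Topology on tame compact groups}\label{sec tame}

In this section we prove Theorem \ref{thm tame}. We fix a tame compact group $C$ in a structure $\cN$, and definability refers to $\cN$. The members of the family in (T1) are called \emph{basic} neighbourhoods.

\begin{nrmk}\label{rmk tame}
By (T1), relative closures, interiors and boundaries of definable subsets of $C^m$ are definable, uniformly in families. There is a countable base of definable open sets. By compactness, a relatively clopen subset of a closed definable set is definable. If $P$ is a closed definable normal subgroup, then $C/P$ is tame, because the quotient map is continuous and open.
\end{nrmk}

\subsection{Finiteness conditions}\label{sub finite}

Here we extract from strong dependence the properties that will be used later. For closed definable $F,F'\subseteq C$ we write
$$F\prec F'$$
if $1\in F$ and $F\cap O$ is a nowhere dense subset of $F'$ for some open $O\ni1$. This is a local version of the relation behind Pillay's topological rank \cite{Pi87}. The sets $FV$, with $V$ basic, form a definable base of neighbourhoods of $F$. So Lemma \ref{lem chain} turns a chain $F_0\prec\dots\prec F_m$ into a pattern of depth $m$ whose $i$-th formula depends only on $F_i$. The witnesses can be taken in any prescribed neighbourhood of $1$.

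\begin{lem}\label{lem dim}
If $C$ is a Lie group of dimension $d$, then there is a chain $F_0\prec\dots\prec F_d$. In particular $d\leq\dpr(C)$.
\end{lem}

\begin{proof}
If a closed definable set $F$ has small inductive dimension at least $e\geq1$, then some definable relatively open subset of $F$ has a boundary of dimension at least $e-1$. This boundary is closed, definable and nowhere dense in $F$. Start from $F_d=C$, descend to a nonempty $F_0$, and translate a point of $F_0$ to $1$.
\end{proof}

For the rest of Section \ref{sec tame} we assume that $C$ is strongly dependent.

\begin{lem}\label{lem cc}
\begin{enumerate}
\item There is no infinite chain $F_0\prec F_1\prec\cdots$.
\item There is no infinite sequence $F_0\supseteq F_1\supseteq\cdots$ of nonempty closed definable sets, each nowhere dense in the preceding one.
\end{enumerate}
\end{lem}

\begin{proof}
In (2) the sets have a common point, which we translate to $1$. In both cases the formulas attached to $F_1,F_2,\dots$ contradict strong dependence.
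\end{proof}

The following lemma adapts an argument of Dolich and Goodrick \cite{DG} for ordered groups.

\begin{lem}\label{lem uf}
\begin{enumerate}
\item The finite members of a definable family of subsets of $C$ have bounded size.
\item Every discrete definable subset of $C$ is finite.
\item Every infinite definable subset of $C$ contains a nonempty closed definable set without isolated points.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that the finite members $D_b$ of a definable family have unbounded size, and fix $r$. Finitely many translates of a basic $V$ cover $C$, so some finite set of the form $cD_b\cap V$ has at least $r$ elements. Starting from any basic $V_0$, we can therefore choose such a set $E_i\subseteq V_{i-1}$, and then a basic $V_i$ for which the sets $eV_i$, $e\in E_i$, are pairwise disjoint subsets of $V_{i-1}$. For fixed $i$ the sets
$$E_1\cdots E_{i-1}\,e\,V_i\qquad(e\in E_i)$$
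are pairwise disjoint instances of a formula depending only on $i$. A product $e_1\cdots e_m$ with $e_l\in E_l$ and $m\geq i$ lies in the one with $e=e_i$. This contradicts strong dependence.

(2) Let $D$ be discrete. The sets $\{x\in D:xV\cap D=\{x\}\}$, for $V$ basic, are finite since $C$ is compact. Each finite subset of $D$ lies in one of them, so (1) applies.

(3) Let $D$ be infinite. By (T2) the interior $D_1$ of $D$ in $\bar D$ is dense in $\bar D$, hence infinite. By (2), $\bar D$ has finitely many isolated points. Take a nonempty definable relatively open subset of $\bar D$ whose closure lies in $D_1$ and avoids these points. Its closure is as required.
\end{proof}

\begin{lem}\label{lem local}
Let $\cF$ be a family of closed definable subsets of $C$ which contains the singletons and is closed under products, inverses and passing to closed definable subsets. Then there are $Z\in\cF$ with $1\in Z$ and an open $V\ni1$ such that:
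\begin{enumerate}
\item $ZZ^{-1}Z\cap V\subseteq Z$;
\item there is no $Y\in\cF$ with $Z\prec Y$;
\item every member of $\cF$ is covered by countably many left translates of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem cc}(1), some $Z_0\in\cF$ containing $1$ satisfies (2). In particular $Z_0$ has nonempty interior in $Y_0=Z_0Z_0^{-1}Z_0$. So $zV\cap Y_0\subseteq Z_0$ for some $z\in Z_0$ and some open $V\ni1$. Put $Z=z^{-1}Z_0$. Then $ZZ^{-1}Z=z^{-1}Y_0$, which gives (1). Since $zZ_0\subseteq Y_0$, we have $Z_0\cap V\subseteq Z$. Hence $Z\prec Y$ would imply $Z_0\prec Y$, and (2) follows.

For (3), let $Z_1$ be a closed definable neighbourhood of $1$ in $Z$ with $Z_1Z_1^{-1}\subseteq V$, so that $Z_1Z_1^{-1}\subseteq Z$. Let $Y\in\cF$. For $y\in Y$, condition (2) applied to $y^{-1}YZ_1$ shows that $yZ_1$ has nonempty interior in $YZ_1$. Therefore a maximal pairwise disjoint family of sets $y_iZ_1$, with $y_i\in Y$, is countable. By maximality $Y\subseteq\bigcup_iy_iZ_1Z_1^{-1}\subseteq\bigcup_iy_iZ$.
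\end{proof}

\subsection{Totally disconnected definable sets}\label{sub td}

Here we remove the profinite part of $C$. The sum of two Cantor sets can be an interval, and the first step is to see that this does not happen for definable sets.

\begin{lem}\label{lem td}
Let $m:C^2\to C$ be the multiplication. If $F\subseteq C^2$ is closed, definable and totally disconnected, then so is $m(F)$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{lem cc}(2), choose a counterexample $F'=m(F)$ such that no nowhere dense subset of $F'$ is a counterexample. Let $O$ be the set of $y\in F'$ such that, for every $x\in F\cap m^{-1}(y)$, the map $m$ sends each neighbourhood of $x$ in $F$ onto a neighbourhood of $y$ in $F'$. This set is definable.

A point of $F'\setminus O$ lies on the boundary in $F'$ of the closed set $m(S)$, for one of the countably many clopen subsets $S$ of $F$. So $O$ is dense in $F'$ by Baire's theorem, and by (T2) its interior $O_1$ in $F'$ is dense too. The set $F'\setminus O_1$ is the image of a closed definable subset of $F$, so it is totally disconnected by the choice of $F'$.

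If $y=m(x)\in O_1$ and $S$ is a small clopen neighbourhood of $x$ in $F$, then $m(S)\subseteq O_1$, and so $m(S)$ is clopen in $F'$. Thus the points of $O_1$ have arbitrarily small clopen neighbourhoods in $F'$. It follows that $F'$ is totally disconnected, a contradiction.
\end{proof}

\begin{prop}\label{prop profinite}
Every neighbourhood $W$ of $1$ contains a definable profinite normal subgroup $P$ such that all totally disconnected closed definable subsets of $C/P$ are finite.
\end{prop}

\begin{proof}
By Lemma \ref{lem td}, we can apply Lemma \ref{lem local} to the family $\cF$ of totally disconnected closed definable subsets of $C$. Let $Z$ and $V$ be as there. We follow van Dantzig's construction of compact open subgroups. Choose an open $V'$ with $1\in V'\subseteq V\cap W$ such that $S=Z\cap V'$ is compact. Then $S$ is definable, and
$$P_0=\{g\in C:gS=S\}$$
is a closed definable subgroup contained in $S$. If $g\in Z$ is close to $1$, then $g^{\pm1}S\subseteq ZZ^{-1}Z\cap V'\subseteq S$. So $P_0$ is a neighbourhood of $1$ in $Z$.

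Let $Y\in\cF$. By Lemma \ref{lem local}(2), each coset $yP_0$ with $y\in Y$ has nonempty interior in $YP_0$. Translating on the right by $P_0$, we see that it is open in $YP_0$. By compactness, $Y$ is covered by finitely many cosets of $P_0$.

In particular all conjugates of $P_0$ are commensurable with $P_0$. Hence $C$ is the union of the closed sets $C_Q=\{g:gQg^{-1}\subseteq P_0\}$, where $Q$ runs over the countably many open subgroups of $P_0$. By Baire's theorem some $C_Q$ has interior, so $C=C_Qg_1\cup\dots\cup C_Qg_t$ for some $g_i$. The group $P_0\cap\bigcap_ig_i^{-1}Qg_i$ has finite index in $P_0$, and all its conjugates lie in $P_0$. Thus the definable normal subgroup $P=\bigcap_{g\in C}gP_0g^{-1}$ has finite index in $P_0$.

The preimage of a totally disconnected closed definable subset of $C/P$ belongs to $\cF$, so it is a finite union of cosets of $P$.
\end{proof}

\subsection{O-minimal arcs}\label{sub arcs}

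Here we produce the orders. In this subsection and the next we assume:
\begin{itemize}
\item[$(*)$] every totally disconnected closed definable subset of $C$ is finite.
\end{itemize}
A \emph{continuum} is a compact connected metrizable space with more than one point. An \emph{arc} is a space homeomorphic to $[0,1]$.

\begin{fact}[{\cite[\S51.IV and \S50.II]{Ku}}]\label{fact menger}
A continuum which has a base of open sets with finite boundaries is locally connected, and hence contains an arc.
\end{fact}

\begin{defn}
An \emph{o-minimal arc} is a definable arc in $C$ whose two natural linear orders are definable, and whose definable subsets are finite unions of points and intervals.
\end{defn}

Translates and inverses of o-minimal arcs are o-minimal arcs.

\begin{prop}\label{prop arc}
Every infinite definable subset of $C$ contains an o-minimal arc.
\end{prop}

\begin{proof}
By Lemmas \ref{lem cc}(2) and \ref{lem uf}(3), the given set contains a nonempty closed definable set $F$, without isolated points, whose nowhere dense closed definable subsets are all finite. Topological notions for subsets of $F$ and $F^2$ will be relative to these spaces. By (T2), every definable subset of $F$ has finite boundary. In particular it is infinite if and only if it has nonempty interior. By $(*)$, $F$ contains a continuum, and by Fact \ref{fact menger} it contains an arc. We do not yet know that this arc is definable.

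\begin{clm}\label{clm graph}
Let $J\subseteq F$ be an arc. There are nonempty definable open sets $O,O'\subseteq F$, a continuous definable finite-to-one map $g:O\to O'\cap J$ and a definable regular open set $R\subseteq F^2$ such that $\partial R\cap(O\times O')$ is the graph of $g$.
\end{clm}

\begin{proof}[Proof of the claim]
For basic $V$ let $R_V$ be the interior of the closure of the open set $\{(x,y)\in F^2:y\in xV\}$. Its boundary $B_V$ is closed and nowhere dense, and $y\in x\bar V$ for all $(x,y)\in\bar{R_V}$.

Let $E_V$ be the set of $y\in F$ for which $\{x:(x,y)\in B_V\}$ is infinite, that is, has interior. It is the union of the closed nowhere dense sets $\{y:U\times\{y\}\subseteq B_V\}$, with $U$ running over a countable base of nonempty open sets. So $E_V$ has empty interior. Being definable, it is finite. Symmetrically, $\{y:(x,y)\in B_V\}$ is finite for all but finitely many $x$. By Lemma \ref{lem uf}(1) there is $s\geq1$ with $|E_V|\leq s$ for all basic $V$.

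Take distinct $x_0,\dots,x_s\in J$, and take $V$ so small that the sets $x_i\bar V$ are pairwise disjoint. One of them, say $x_0\bar V$, misses $E_V$. Put $R=R_V$ and $B(x)=\{y:(x,y)\in B_V\}$. For $x\in F$ near $x_0$ we have $x_0\in xV$, while $x\bar V$ misses $E_V\cup\{x_1\}$. So the connected set $\{x\}\times J$ meets both $R$ and its complement. Discarding finitely many points, we obtain a nonempty open $O_0\subseteq F$ such that, for $x\in O_0$, the set $B(x)$ is finite, meets $J$ and misses $E_V$.

Fix a countable base of definable open subsets of $F$. For each $x\in O_0$ some $O'$ in this base satisfies:
\begin{itemize}
\item[(a)] $B(x)\cap\bar{O'}$ consists of one point $g(x)$, and $g(x)\in O'$;
\item[(b)] $g(x)\in J$.
\end{itemize}
By Baire's theorem there is a single $O'$ for which the points satisfying (a) and (b) are dense in a nonempty definable open $O_1\subseteq O_0$. The set of $x\in O_1$ satisfying (a) is definable and infinite, so its interior $O$ is nonempty. The graph of $g$ is closed in $O\times\bar{O'}$, so $g$ is continuous on $O$. As $J$ is closed and (b) holds on a dense subset of $O$, we get $g(O)\subseteq J$. Finally $g$ is finite-to-one because it takes no value in $E_V$.
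\end{proof}

We apply the claim twice. First let $J$ be any arc in $F$. The set $g(O)\subseteq J$ is definable and infinite, so $J$ has nonempty interior in $F$. Let $F_1\subseteq J$ be the closure of a nonempty definable open subset of $F$. It has finite boundary in $F$, hence in $J$, so it is a finite union of points and subarcs. Its components are clopen in $F_1$ and therefore definable. Replacing $F$ by an infinite component, we may assume that $F$ is an arc. Now every definable subset of $F$ is a finite union of points and intervals. Taking components as before, we also see that each point has arbitrarily small neighbourhoods which are definable closed intervals.

Next apply the claim with $J=F$, and let $<$ be a natural order of $F$. Choose $a\in O$ such that neither $a$ nor $g(a)$ is an end point of $F$. Choose definable closed intervals $I\subseteq O$ around $a$ and $I'\subseteq O'$ around $g(a)$ such that $g(I)$ lies strictly between the end points of $I'$. The complement of the graph of $g$ in $I\times I'$ has two components, given by $y<g(x)$ and by $y>g(x)$. Each of them is contained in $R$ or disjoint from $\bar R$. Since $R$ is regular open and $(a,g(a))\in\partial R$, exactly one is contained in $R$. So the relation $y<g(x)$ on $I\times I'$ is definable. Hence $<$ is definable on the nondegenerate closed interval $g(I)$, which is an o-minimal arc.
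\end{proof}

\subsection{Products of o-minimal arcs}\label{sub products}

Here we show that finitely many arcs account for the whole group, and we deduce Theorem \ref{thm tame}.

\begin{prop}\label{prop cover}
Assume $(*)$. Either $C$ is finite, or it is covered by finitely many translates of a product $I_1\cdots I_k$ of o-minimal arcs.
\end{prop}

\begin{proof}
Let $\cF$ consist of the closed definable subsets of finite products of singletons and o-minimal arcs. Take $Z$ and $V$ from Lemma \ref{lem local}. It suffices to show that $Z$ has nonempty interior in $C$.

Let $S$ be a closed definable neighbourhood of $1$ with $S^{-1}S\subseteq V$. By Lemma \ref{lem local}(1), the condition $x^{-1}y\in Z$ defines an equivalence relation on $S$ with closed classes, and each set $S\cap cZ$ lies within one class. If there are only countably many classes, then $Z$ has interior by Baire's theorem. So suppose that there are uncountably many. By Lemma \ref{lem cc}(2) there is a closed definable $F\subseteq S$ which meets uncountably many classes, while each of its nowhere dense closed definable subsets meets only countably many.

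Suppose that uncountably many classes have infinite intersection with $F$. By $(*)$ each of these intersections contains a continuum. For some $O$ in a countable base of definable open sets, uncountably many of these continua meet both $O$ and its complement. They all meet the boundary of $O\cap F$ in $F$, contrary to the choice of $F$.

Consequently the set of $x\in F$ whose class has finite intersection with $F$ is infinite. It is definable by Lemma \ref{lem uf}(1), so it contains an o-minimal arc $I$ by Proposition \ref{prop arc}. Each translate $cZ$ meets $I$ in a finite set. But $I$ is uncountable and belongs to $\cF$. This contradicts Lemma \ref{lem local}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tame}]
Take $P$ from Proposition \ref{prop profinite}. The group $L=C/P$ is tame and strongly dependent, and satisfies $(*)$. We may assume that $L$ is infinite. Let $I_1,\dots,I_k$ be given by Proposition \ref{prop cover}. Glue copies of these arcs end to end, attach one more copy of $I_1$ at each extremity, and delete the two outer end points. The result is a definable linear order $R\simeq(\RR,<)$ containing each $I_i$ as a closed interval. The structure induced on $R$ by $\cN$ is o-minimal.

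Multiplication gives a continuous definable surjection
\begin{equation}\label{eq param}
\sigma:\Delta=\{r_1,\dots,r_t\}\times I_1\times\dots\times I_k\longrightarrow L,
\end{equation}
where the points $r_j\in R$ index the translates. Let $s(c)$ be the lexicographically least point of the compact set $\sigma^{-1}(c)$. Then $s:L\to R^{k+1}$ is a definable injection, so $L$ is o-minimal in $\cN$.

By cell decomposition, $s(L)$ is a countable union of sets homeomorphic to closed cubes. On each of them $\sigma$ is injective, hence an embedding. By Baire's theorem one of the images has interior in $L$. So $L$ is locally Euclidean, and it is a Lie group by von Neumann's solution of Hilbert's fifth problem for compact groups \cite{vN}. The last assertion of the theorem holds because Lie groups have no small subgroups.
\end{proof}

\section{Ellis groups and interpretability}\label{sec ellis}

In this section $G$ is any group definable in an NIP theory. We prove:

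\begin{thm}\label{thm interp}
There are a compact group $\tK$, a surjection $\rho:G\to\tK$ and a continuous epimorphism $f:\tK\to K$ with $f\circ\rho=\pi$, with the following property. Every neighbourhood of $1$ in $\tK$ contains a closed normal subgroup $N$ such that $\tK/N$ is interpreted via $\rho$ modulo $N$ and is tame in $\MM\Sh$. If $G$ is definably amenable, one can take $\tK=K$ and $\rho=\pi$.
\end{thm}

\subsection{Preliminary remarks on the Ellis group}\label{sub ellis}

Fix a small model $M$ such that $\Gamma=G(M)$ maps onto $K$. Let $\beta\Gamma$ be the semigroup of all ultrafilters on $\Gamma$. Its product is given by
$$X\in p_1\cdots p_l\iff(\forall^{p_1}\gamma_1)\cdots(\forall^{p_l}\gamma_l)\ \ \gamma_1\cdots\gamma_l\in X,$$
where $\forall^p$ means ``for $p$-almost all''. The maps $p\mapsto\gamma ph$, for $\gamma\in\Gamma$ and $h\in\beta\Gamma$, are continuous.

\begin{nrmk}\label{rmk approx}
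Consider finitely many statements of the form $X\in p_1\cdots p_l$. Working position by position from left to right, we can replace the ultrafilters by elements of $\Gamma$ without changing any truth value. Elements of $\Gamma$ are kept, and the same ultrafilter in the same position is always replaced by the same element.

For $X\subseteq\Gamma$ externally definable and $g,h\in\beta\Gamma$, put
$$[X;g,h]=\{p\in\beta\Gamma:X\in gph\}.$$
The formula $yxz\in X$ is NIP. By the replacement just described, there is therefore a bound, depending only on $X$, on the size of an independent family of sets $[X;g,h]$. As usual, the same then holds for Boolean combinations of bounded length of such sets, with $X$ in a fixed finite collection.
\end{nrmk}

Let $\cI$ be a minimal left ideal of $\beta\Gamma$, let $u\in\cI$ be an idempotent, and put $E=u\cI$.

\begin{fact}[{\cite[Chapters I and IX]{Gl}}]\label{fact ellis}
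\begin{enumerate}
\item $E$ is a group with identity $u$. The ideal $\cI$ is closed, $\Gamma u$ is dense in it, and $pu=p$ for $p\in\cI$. Right multiplication by an element of $E$ is a homeomorphism of $\cI$.
\item $E$ has a quasi-compact topology, the $\tau$-topology, in which $x$ belongs to the closure of $B$ if and only if $\{\gamma:\gamma B\cap O\neq\emptyset\}\in u$ for every neighbourhood $O$ of $x$ in $\beta\Gamma$. Left and right translations of $E$ are homeomorphisms.
\item The intersection $H$ of the closures of all $\tau$-neighbourhoods of $u$ is a closed normal subgroup, and $E/H$ is a compact Hausdorff topological group.
\end{enumerate}
\end{fact}

From now on $E$ carries the $\tau$-topology, while $\cI$ keeps the topology of $\beta\Gamma$. The map $\pi$ extends from $\Gamma$ to a continuous homomorphism $\beta\Gamma\to K$, which sends $u$ to $1$. Let $\hat\pi$ be its restriction to $E$. Then $\hat\pi(u\gamma u)=\pi(\gamma)$, and $\hat\pi$ is continuous by Fact \ref{fact ellis}(2). Every continuous homomorphism of $E$ onto a compact Hausdorff group factors through the open map $E\to E/H$, and so is open.

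For each closed neighbourhood $W$ of $1$ in $K$, choose an $M$-definable $Y_W\subseteq G$ and an open $W_0\ni1$ with
\begin{equation}\label{eq sandwich}
\pi^{-1}(W_0)\subseteq Y_W\subseteq\pi^{-1}(W).
\end{equation}
If $G$ is definably amenable, take $p$ as in Fact \ref{fact amenable}, concentrated on $G^{00}$, and replace $Y_W$ by $\{g\in G:g^{-1}Y_W\in p\}$. This set is externally definable, still satisfies \eqref{eq sandwich}, and is a union of cosets of $G^{00}$. In either case put $X_W=Y_W\cap\Gamma$, and let $\cX$ be the collection of these externally definable subsets of $\Gamma$. For $X\in\cX$ put
$$A_X=\{g\in E:X\in g\},\qquad U_X=\intr\bar{A_X}.$$

The next lemma is a weak form of a constructibility phenomenon found in \cite{CGK}.

\begin{lem}\label{lem boundary}
The boundary of $A_X$ is nowhere dense in $E$.
\end{lem}

\begin{proof}
Otherwise $O\cap A_X$ and $O\setminus A_X$ are both dense in some nonempty open $O\subseteq E$. We find, for every $m$, elements $\gamma_1,\dots,\gamma_m\in\Gamma$ such that the sets $[X;\gamma_i,1]$ are independent on $O$. This contradicts Remark \ref{rmk approx}.

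Suppose that $\gamma_1,\dots,\gamma_m$ are given. Each of the $2^m$ atoms they determine is clopen in $\beta\Gamma$ and contains a point of $O$. By Fact \ref{fact ellis}(2), for $u$-almost all $\gamma$ every atom meets both $\gamma(O\cap A_X)$ and $\gamma(O\setminus A_X)$. For such a $\gamma$, the elements $\gamma_1\gamma,\dots,\gamma_m\gamma,1$ are as required.
\end{proof}

If $x\in U_X$, then $H\subseteq x^{-1}\bar{U_X}$ by the definition of $H$. So the open set $U_XH$ lies in $\bar{U_X}$, and it equals $U_X$ because $U_X$ is regular open. Put
$$N_X=\{n\in E:U_Xhn=U_Xh\text{ for all }h\in E\}.$$
This is a normal subgroup containing $H$. It is closed, since the stabilizer of a regular open subset of the topological group $E/H$ is closed. We define
$$\tK=E\Big/\bigcap_{X\in\cX}N_X.$$
For $X=X_W$, \eqref{eq sandwich} gives $\hat\pi^{-1}(W_0)\subseteq U_X\subseteq\hat\pi^{-1}(W)$. Hence $u\in U_X$ and $N_X\subseteq\hat\pi^{-1}(W)$. So $\hat\pi$ induces a continuous epimorphism $f:\tK\to K$.

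\begin{lem}\label{lem amenable}
If $G$ is definably amenable, then $f$ is an isomorphism.
\end{lem}

\begin{proof}
Let $X=X_W$. We have $Y_W=\pi^{-1}(D)$ for some $D\subseteq K$, whose boundary is nowhere dense by Lemma \ref{lem noiseless}. Also $\hat\pi^{-1}(\intr D)\subseteq A_X\subseteq\hat\pi^{-1}(\bar D)$. As $\hat\pi$ is continuous and open, $U_X=\hat\pi^{-1}(\intr\bar D)$. Thus $N_X\supseteq\ker\hat\pi$.
\end{proof}

\subsection{Small boxes}\label{sub boxes}

Here we find a base of bounded complexity in quotients of $\tK$. Fix a nonempty finite $\Sigma\subseteq\cX$. Put
$$C=C_\Sigma=E\Big/\bigcap_{X\in\Sigma}N_X,$$
and let $\theta:E\to C$ be the quotient map. The group $\tK$ is the inverse limit of the groups $C_\Sigma$. For $X\in\Sigma$ let $U_X^+=\theta(U_X)$, a regular open subset of $C$ with preimage $U_X$, and let $U_X^-=C\setminus\bar{U_X^+}$. By construction:
\begin{equation}\label{eq faithful}
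\text{if }n\in C\setminus\{1\},\text{ then }U_X^+hn\neq U_X^+h\text{ for some }X\in\Sigma\text{ and }h\in C.
\end{equation}

If two regular open sets differ, then one of them is not contained in the closure of the other, so their symmetric difference has positive Haar measure $\mu$. By \eqref{eq faithful}, the continuous function $n\mapsto\max_{X,h}\mu(U_X^+hn\sd U_X^+h)$ therefore vanishes only at $1$. Hence $C$ is metrizable, and we fix a bi-invariant metric on it.

\begin{defn}
A \emph{$k$-box} is an open subset of $C$ of the form
\begin{equation}\label{eq box}
Z=\{c\in C:\theta(g_i)\,c\,\theta(h_i)\in U_{X_i}^{\epsilon_i}\text{ for }i=1,\dots,l\},
\end{equation}
where $l\leq k$, $g_i,h_i\in E$, $X_i\in\Sigma$ and $\epsilon_i\in\{+,-\}$.
\end{defn}

\begin{fact}[\cite{CCT}]\label{fact teaching}
For every $d$ there is $k$ with the following property. For all $s$, every nonempty $\mathcal C\subseteq\{0,1\}^s$ of VC-dimension at most $d$ has an element which is determined, within $\mathcal C$, by at most $k$ of its coordinates.
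\end{fact}

\begin{lem}\label{lem boxes}
There is $k$ such that the $k$-boxes form a base for the topology of $C$.
\end{lem}

\begin{proof}
Let $c\neq c'$ and $n=c^{-1}c'$. By \eqref{eq faithful} there are $X$, $h$ and $x$ such that one of $x$, $xn$ lies in $U_X^+h$ and the other lies in $U_X^-h$. Translating on the left by $cx^{-1}$, we get a two-sided translate of $U_X^+$ which contains one of $c,c'$ and whose closure omits the other. This is an open condition on $(c,c')$. So, given $\varepsilon>0$, there are finitely many such translates $T_1,\dots,T_s$ which separate all pairs at distance at least $\varepsilon$.

Let $\Omega=C\setminus\bigcup_j\partial T_j$, a dense open set. Let $\mathcal C\subseteq\{0,1\}^s$ be the set of membership patterns in $T_1,\dots,T_s$ of points of $\Omega$. Each of these patterns occurs on a nonempty open set, and hence on a nonempty open subset of $E$. By Lemma \ref{lem boundary}, $\theta^{-1}(T_j)$ differs from a set $E\cap[X;g,h]$ by a nowhere dense set. So the pattern also occurs for the sets $[X;g,h]$, and Remark \ref{rmk approx} bounds the VC-dimension of $\mathcal C$ independently of $\varepsilon$.

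By Fact \ref{fact teaching} there is a nonempty $k$-box $Z$, with $k$ independent of $\varepsilon$, such that all points of $Z\cap\Omega$ have the same pattern. Then $Z$ has diameter at most $\varepsilon$. Translates of $k$-boxes are $k$-boxes, so the lemma follows.
\end{proof}

We fix such a $k$ and say simply ``box''. To dispose of the nowhere dense errors, choose an ultrafilter $q$ on the set $E$ which contains all neighbourhoods of $u$ and no nowhere dense set. For a box $Z$ put
$$Z^*=\{c\in C:(\forall^qx)\ c\,\theta(x)\in Z\},$$
so that $Z\subseteq Z^*\subseteq\bar Z$. Write $X^+=X$ and $X^-=\Gamma\setminus X$. If $Z$ is given by \eqref{eq box}, then Lemma \ref{lem boundary} shows that for all $y\in E$,
\begin{equation}\label{eq star}
\theta(y)\in Z^*\iff(\forall^qx)\ \bigwedge_{i\leq l}\ X_i^{\epsilon_i}\in g_i\,y\,x\,h_i.
\end{equation}

\begin{lem}\label{lem dense}
The set $\theta(u\Gamma u)$ is dense in $C$.
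\end{lem}

\begin{proof}
Let $Z$ be a nonempty box and put $Y=\{p\in\cI:\theta(up)\in Z^*\}$. Finitely many right translates of $Z$ cover $C$, so finitely many sets $Yg$ with $g\in E$ cover $\cI$. By Fact \ref{fact ellis}(1), $Y$ is therefore dense in some nonempty open $O\subseteq\cI$.

We have $g_iu=g_i$. So by \eqref{eq star}, $Y$ agrees on any finite subset of $\cI$ with a set of the form
$$\bigcap_{i\leq l}[X_i^{\epsilon_i};\gamma_i,xh_i],\qquad\gamma_i\in\Gamma,\ x\in E;$$
one chooses first $x$ and then the $\gamma_i$. These sets are clopen. Suppose that $O\setminus Y$ is also dense in $O$, and that $m$ of these sets are independent on $O$. In the trace on $O$ of each of their atoms, pick one point in $Y$ and one outside $Y$. A further set which agrees with $Y$ on these points gives $m+1$ sets independent on $O$. For large $m$ this contradicts Remark \ref{rmk approx}.

Thus $Y$ has interior in $\cI$, and so it contains some $\gamma u$. Then $\theta(u\gamma u)\in\bar Z$, and we conclude by Lemma \ref{lem boxes}.
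\end{proof}

\begin{lem}\label{lem formula}
There is one formula $\psi$ of $T$ such that, for every box $Z$, the set
$$S_Z=\{(\alpha,\gamma,\delta)\in\Gamma^3:\theta(u\alpha u)\,\theta(u\gamma u)\,\theta(u\delta u)\in Z^*\}$$
is externally definable in $M$ by $\psi$.
\end{lem}

\begin{proof}
By \eqref{eq star}, a triple belongs to $S_Z$ if and only if
$$(\forall^qx)\ \bigwedge_{i\leq l}\ X_i^{\epsilon_i}\in g_i\,\alpha\,u\,\gamma\,u\,\delta\,(xh_i).$$
Given finitely many triples, choose one $x$ which gives the correct truth value for all of them, and apply Remark \ref{rmk approx}. On these triples $S_Z$ then agrees with a condition
$$\bigwedge_{i\leq l}\ a_i\,\alpha\,b\,\gamma\,c\,\delta\,d_i\in X_i^{\epsilon_i},\qquad a_i,b,c,d_i\in\Gamma.$$
Each $X_i$ in turn agrees on finite sets with instances of a fixed formula. There are finitely many choices of $l$, $X_i$ and $\epsilon_i$, and these can be coded in a single formula.
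\end{proof}

\subsection{The interpretation}\label{sub interp}

Here we pass from $M$ to the monster model.

\begin{proof}[Proof of Theorem \ref{thm interp}]
Let $\rho_0:\Gamma\to\tK$ send $\gamma$ to the class of $u\gamma u$. Its image is dense by Lemma \ref{lem dense}. Two disjoint closed subsets of $\tK$ have disjoint images in some $C_\Sigma$. Cover one image by finitely many boxes whose closures miss the other. By Lemma \ref{lem formula}, with two of the variables equal to $1$, the preimages under $\rho_0$ of the two closed sets are then separated by a set definable in $M\Sh$.

Let $\MM'\succ M\Sh$ be as in Remark \ref{rmk monster}. For $a\in G$ consider the sets $\bar{\rho_0(Y)}$, where $Y\subseteq\Gamma$ is definable in $M\Sh$ and $a\in Y'$. By compactness and the separation just proved, they have exactly one common point $\rho(a)$. This is the standard extension of a definable map \cite[Lemma 3.2]{GPP}: $\rho:G\to\tK$ extends $\rho_0$ and is logic-continuous in $\MM'$. Its image is closed and dense, so $\rho$ is onto. We have $f\circ\rho_0=\pi$ on $\Gamma$. Hence $f(\rho(a))\in\pi(Y)$ for every $M$-definable $Y\ni a$, and so $f\circ\rho=\pi$.

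The kernels of the maps $\tK\to C_\Sigma$ are arbitrarily small. In view of Lemma \ref{lem amenable}, it remains to show that $C=C_\Sigma$ is interpreted via the induced map $\rho_\Sigma:G\to C$, and that it is tame.

Let $Z$ be a box and let $a_1,a_2,a_3\in G$. We claim that
\begin{equation}\label{eq transfer}
\textstyle\prod_i\rho_\Sigma(a_i)\in Z\ \Longrightarrow\ (a_1,a_2,a_3)\in S_Z'\ \Longrightarrow\ \prod_i\rho_\Sigma(a_i)\in\bar Z.
\end{equation}
Given neighbourhoods $O_i$ of $\rho_\Sigma(a_i)$, there are sets $Y_i\subseteq\Gamma$ definable in $M\Sh$ with $a_i\in Y_i'$ and $\rho_\Sigma(Y_i)\subseteq O_i$. If the triple is in $S_Z'$, then $S_Z$ meets $Y_1\times Y_2\times Y_3$, so $O_1O_2O_3$ meets $\bar Z$. If it is not, then in the same way $O_1O_2O_3$ meets $C\setminus Z$. This proves \eqref{eq transfer}.

Take boxes $Z_m\ni1$ with diameters tending to $0$. By \eqref{eq transfer}, the sets $S'_{Z_m}$ converge pointwise to
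$$\{(a_1,a_2,a_3)\in G^3:\rho_\Sigma(a_1)\rho_\Sigma(a_2)\rho_\Sigma(a_3)=1\}.$$
By Lemma \ref{lem formula} and Remark \ref{rmk monster}, all of them are externally definable in $\MM$ by $\psi$. So their limit is too. Since $\rho_\Sigma$ is onto and $\rho_\Sigma(1)=1$, equality, inversion and multiplication in $C$ can be defined from this relation. Thus $C$ is interpreted via $\rho_\Sigma$.

Now let $X\in\Sigma$ and $Z=U_X^+$, and put $Y=\{a:(a,1,1)\in S'_Z\}$. The sets $\rho_\Sigma(Y)$ and $\rho_\Sigma(G\setminus Y)$ are closed and definable in $\MM\Sh$. By \eqref{eq transfer}, and since $Z$ is regular open, they are $\bar Z$ and $C\setminus Z$. So $U_X^+$ and $U_X^-$ are definable, and the boxes form a definable family. Lemma \ref{lem boxes} now gives (T1). Finally, (T2) is Lemma \ref{lem noiseless} applied to $\rho_\Sigma$ in $\MM'$.
\end{proof}

\section{Applications to definable groups}\label{sec appl}

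In this section we combine Theorems \ref{thm tame} and \ref{thm interp} and prove the remaining results of the Introduction.

\subsection{The structure of $G/G^{00}$}\label{sub structure}

Here we prove the Structure Theorem and draw its consequences for an arbitrary Lie quotient of $K$.

\begin{proof}[Proof of Theorem \ref{thm main}]
Take $\tK$, $\rho$ and $f$ from Theorem \ref{thm interp}, so that (c) holds. An open neighbourhood $O$ of $1$ contains a closed normal $N_0$ such that $C=\tK/N_0$ is interpreted via $\rho$ and is tame. By Subsection \ref{sub patterns}, $C$ is strongly dependent. Some neighbourhood of $1$ in $C$ has its preimage inside $O$. Apply Theorem \ref{thm tame} to this neighbourhood, and let $N$ be the preimage of $P$. This gives (b), with $\tK/N$ tame by Remark \ref{rmk tame}.

Lie groups have no small subgroups, so every Lie quotient of $\tK$ factors through one of these groups $\tK/N$. By Lemma \ref{lem dim} they all have dimension at most $\dpr(G)$.

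Suppose that their dimensions are unbounded. Then we can choose subgroups $N_1\supseteq N_2\supseteq\cdots$ of this kind with $\dim(\tK/N_j)$ strictly increasing. Each $N_{j+1}$ has infinite index in $N_j$, so it is nowhere dense in $N_j$. By (T1), each $N_j$ has a base of neighbourhoods in $\tK$ whose preimages under $\rho$ form a definable family in $\MM\Sh$. Lemma \ref{lem chain}, applied in $\tK$, now attaches a formula to each of $N_2,N_3,\dots$ so that every finite initial segment is a pattern on $G$. This contradicts strong dependence and proves (a).
\end{proof}

\begin{cor}\label{cor lie}
Let $G$ be strongly dependent, let $K_1$ be a Lie quotient of $K$, and let $\pi_1:G\to K_1$ be the natural map.
\begin{enumerate}
\item The images in $K_1^m$ of the members of a definable family of subsets of $G^m$ have a bounded finite number of connected components.
\item If the identity component of $K_1$ is semisimple, then $K_1$ is interpreted via $\pi_1$ and is o-minimal in $\MM\Sh$.
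\end{enumerate}
\end{cor}

\begin{proof}
The map $\pi_1$ factors through a tame Lie group $L=\tK/N$ as above. We may assume that $L$ is infinite.

(1) Take the images of the sets in $L^m$ and pull them back to $\Delta^m$ by the map \eqref{eq param}. We get a definable family in an o-minimal structure on $\RR$. The sets in question are continuous images of its members.

(2) Let $Q$ be the kernel of $L\to K_1$. The Lie algebra of $Q$ has a complementary semisimple ideal, corresponding to a connected subgroup $S$ of $L$. Then $Q^0$ is the identity component of the centralizer of $S$. That centralizer is the centralizer of a finite set, by the descending chain condition on closed subgroups. So $Q^0$ and $Q$ are definable by Remark \ref{rmk tame}. Hence $K_1$ is interpreted via $\pi_1$ and is tame, and Theorem \ref{thm tame} applies.
\end{proof}

\begin{expl}\label{expl sharp}
(1) The valuation ring of a $p$-adically closed field has dp-rank $1$ and is compactly dominated, with $K=\ZZ_p$. So $K$ need not be a Lie group, and the converse of Theorem \ref{thm pillay}(3) fails.

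(2) Let $T$ be the theory of two disjoint copies of $(\RR,+,<)$. Let $G$ be the product of the two groups $[0,1)$ with addition modulo $1$, so that $K=(\RR/\ZZ)^2$. Every externally definable subset of $G$ is a finite union of rectangles, so the preimage of the diagonal of $K$ is not externally definable. Hence Corollary \ref{cor lie}(2) does not extend to all Lie quotients, and $N$ cannot be prescribed in Theorem \ref{thm main}(b).

(3) The structure $(\RR,+,\cdot,2^{\ZZ})$ is NIP; see \cite[Section 2]{Wa}. In a monster model, the standard part map sends the group $[0,1)$ onto $\RR/\ZZ$. The image of the set of powers of $2$ in $[0,1)$ has infinitely many components. So Corollary \ref{cor lie}(1), and with it Theorem \ref{thm main}, needs more than NIP.
\end{expl}

\subsection{The real field}\label{sub field}

Here only NIP is assumed.

\begin{proof}[Proof of Corollary \ref{cor field}]
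The identity component of $\tK$ maps onto that of $K$. So by Theorem \ref{thm interp}, $\MM\Sh$ interprets a compact group $C$ whose identity component $C^0$ is not abelian. By the structure theorem for compact connected groups \cite[Chapter 9]{HM}, $C^0$ has a closed normal subgroup $S$ which is a connected almost simple Lie group, and distinct subgroups of this kind commute.

Take a Lie quotient of $C$ in which $S$ has nontrivial image. If $c\in C$ maps into the identity component of this quotient, then $S$ and $cSc^{-1}$ have the same non-abelian image. They do not commute, so they are equal. Thus $S$ has a finite number $t$ of conjugates. Let $S_1$ be their product.

For a non-central $a\in S$, some power $(a^S)^m$ of its conjugacy class is all of $S$. Hence $S_1=(a^C)^{mt}$ is definable, and so is $S=(a^{S_1})^m$. The compact simple Lie group $S/Z(S)$ interprets the real field by \cite{NP}.
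\end{proof}

\subsection{Compact domination}\label{sub domination}

Here we treat the case of equality. Assume that $\dim K=\dpr(G)=n$, and let $K_1$ be a Lie quotient of $K$ of dimension $n$. Let $\mu$ be its Haar measure and $\pi_1:G\to K_1$ the natural map. By the proof of Theorem \ref{thm main}, $K_1$ is a quotient of a tame Lie group $\tK/N$ of dimension at most $n$. The kernel is finite, hence definable. So $K_1$ is interpreted via $\pi_1$ and is tame. The point of the next lemma is that $K_1$ already uses up the whole dp-rank of $G$.

\begin{lem}\label{lem null}
Let $M$ be a small model and let $(X_b)$ be an $M$-definable family of subsets of $G$. If $b$ and $b'$ have the same type over $M$, then $\mu(\pi_1(X_b\sd X_{b'}))=0$.
\end{lem}

\begin{proof}
Using a coheir, we find $c$ such that $(b,c)$ and $(b',c)$ both begin $M$-indiscernible sequences. So it is enough to show that $B=\pi_1(X_{b_0}\sd X_{b_1})$ is null whenever $(b_i)_{i\in\ZZ}$ is $M$-indiscernible. Suppose that $\mu(B)>0$. Fix $r$ and put $Y_j=X_{b_{2j}}\sd X_{b_{2j+1}}$ for $j=1,\dots,r$.

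For $y\in B$ and $j\leq r$, there is a point of $\pi_1^{-1}(y)$ which lies in $Y_j$ and in no other $Y_{j'}$. Indeed, take $a\in\pi_1^{-1}(y)$ in $X_{b_0}\sd X_{b_1}$. By NIP, the truth value of $a\in X_{b_i}$ is eventually constant as $i\to-\infty$ and as $i\to+\infty$. Choose $2(j-1)$ indices far to the left, then the indices $0$ and $1$, and then $2(r-j)$ indices far to the right. An automorphism over $M$ sends the corresponding tuple to $(b_2,\dots,b_{2r+1})$. It preserves $\pi_1^{-1}(y)$, so it sends $a$ to the required point.

Let $O$ be a neighbourhood of $1$ in $K_1$ such that $\mu(B\setminus By^{-1})<\mu(B)/r^n$ for all $y\in O$. By Lemmas \ref{lem dim} and \ref{lem chain} there is a pattern of depth $n$ on $K_1$, whose formulas do not depend on $r$, with instances $D_{i,j}$ and witnesses $y_\eta\in O$ for $\eta\in\{1,\dots,r\}^n$. By the choice of $O$ there is $g\in K_1$ with $gy_\eta\in B$ for all $\eta$. By the previous paragraph, the rows $(\pi_1^{-1}(gD_{i,j}))_j$ together with the row $(Y_j)_j$ form a pattern of depth $n+1$ on $G$ in $\MM\Sh$. This contradicts $\dpr(G)=n$.
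\end{proof}

\begin{proof}[Proof of Theorem \ref{thm pillay}]
By Theorem \ref{thm main}(a), $\dim K$ is finite and at most $\dpr(G)$. The kernel of a Lie quotient of maximal dimension has finite image in every Lie quotient of $K$, so it is profinite. This proves (1) and (2).

For (3) we keep the notation above. The definable sets $X\subseteq G$ with $\mu(\pi_1(X))=0$ form a proper, translation invariant ideal. Let $p$ be a global type in $G$ containing none of them. By Lemma \ref{lem null}, all translates of $p$ are invariant over any small model. By Fact \ref{fact amenable}, $G^{00}$ stabilizes $p$, and we may assume that $p$ concentrates on $G^{00}$.

Let $X\subseteq G$ be definable and put $B=\pi(X)\cap\pi(G\setminus X)$. For $y\in B$ consider the group
$$S_y=\{g\in G^{00}:gX\cap\pi^{-1}(y)=X\cap\pi^{-1}(y)\}.$$
Since $G^{00}$ acts transitively on $\pi^{-1}(y)$, there is $s_y\in G^{00}\setminus S_y$. Let $M$ be a small model containing all the $s_y$ and the parameters of $X$. Each $S_y$ is invariant under $\mathrm{Aut}(\MM/M)$. If $g$ realizes $p|M$, then so does $s_yg$. Hence $g\in S_y$ would imply $s_yg\in S_y$, and so $s_y\in S_y$. Therefore no realization of $p|M$ lies in any $S_y$.

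Let $g_0$ realize $p|M$ and let $g_1$ realize $p|Mg_0$. As $g_0\in G^{00}$ stabilizes $p$, the element $g_0^{-1}g_1$ realizes $p|M$. It follows that $g_0X\sd g_1X$ meets $\pi^{-1}(y)$ for every $y\in B$, that is,
$$B\subseteq\pi(g_0X\sd g_1X).$$
But $g_0$ and $g_1$ have the same type over $M$. By Lemma \ref{lem null} the image of $B$ in $K_1$ is null, and so $B$ is null in $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKS} M. Bays, I. Kaplan and P. Simon, \emph{Density of compressible types and some consequences}, J. Eur. Math. Soc. 27 (2025).

\bibitem{BOPP} A. Berarducci, M. Otero, Y. Peterzil and A. Pillay, \emph{A descending chain condition for groups definable in o-minimal structures}, Ann. Pure Appl. Logic 134 (2005), 303--313.

\bibitem{CCT} X. Chen, Y. Cheng and B. Tang, \emph{On the recursive teaching dimension of VC classes}, Advances in Neural Information Processing Systems 29 (2016).

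\bibitem{CGK} A. Chernikov, K. Gannon and K. Krupi\'nski, \emph{Definable convolution and idempotent Keisler measures III. Generic stability, generic transitivity, and revised Newelski's conjecture}, J. London Math. Soc. 114 (2026), e70639.

\bibitem{DG} A. Dolich and J. Goodrick, \emph{Strong theories of ordered Abelian groups}, Fund. Math. 236 (2017), 269--296.

\bibitem{EMPRT} M. Edmundo, M. Mamino, L. Prelli, J. Ramakrishnan and G. Terzo, \emph{On Pillay's conjecture in the general case}, Adv. Math. 310 (2017), 940--992.

\bibitem{EO} M. Edmundo and M. Otero, \emph{Definably compact abelian groups}, J. Math. Log. 4 (2004), 163--180.

\bibitem{ES} P. Eleftheriou and S. Starchenko, \emph{Groups definable in ordered vector spaces over ordered division rings}, J. Symbolic Logic 72 (2007), 1108--1140.

\bibitem{GPP} J. Gismatullin, D. Penazzi and A. Pillay, \emph{On compactifications and the topological dynamics of definable groups}, Ann. Pure Appl. Logic 165 (2014), 552--562.

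\bibitem{Gl} S. Glasner, \emph{Proximal flows}, Lecture Notes in Math. 517, Springer, 1976.

\bibitem{Ho} W. Hodges, \emph{Model theory}, Cambridge University Press, 1993.

\bibitem{HM} K. H. Hofmann and S. A. Morris, \emph{The structure of compact groups}, de Gruyter, 1998.

\bibitem{Hr} E. Hrushovski, \emph{Approximate equivalence relations}, arXiv:2406.19513.

\bibitem{HPP} E. Hrushovski, Y. Peterzil and A. Pillay, \emph{Groups, measures, and the NIP}, J. Amer. Math. Soc. 21 (2008), 563--596.

\bibitem{HP} E. Hrushovski and A. Pillay, \emph{On NIP and invariant measures}, J. Eur. Math. Soc. 13 (2011), 1005--1061.

\bibitem{KP} K. Krupi\'nski and A. Pillay, \emph{Generalised Bohr compactification and model-theoretic connected components}, Math. Proc. Cambridge Philos. Soc. 163 (2017), 219--249.

\bibitem{Ku} K. Kuratowski, \emph{Topology}, Vol. II, Academic Press, 1968.

\bibitem{NP} A. Nesin and A. Pillay, \emph{Some model theory of compact Lie groups}, Trans. Amer. Math. Soc. 326 (1991), 453--463.

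\bibitem{vN} J. von Neumann, \emph{Die Einf\"uhrung analytischer Parameter in topologischen Gruppen}, Ann. of Math. 34 (1933), 170--190.

\bibitem{Pe} Y. Peterzil, \emph{Returning to semi-bounded sets}, J. Symbolic Logic 74 (2009), 597--617.

\bibitem{Pi87} A. Pillay, \emph{First order topological structures and theories}, J. Symbolic Logic 52 (1987), 763--778.

\bibitem{Pi04} A. Pillay, \emph{Type-definability, compact Lie groups, and o-minimality}, J. Math. Log. 4 (2004), 147--162.

\bibitem{Sh08} S. Shelah, \emph{Minimal bounded index subgroup for dependent theories}, Proc. Amer. Math. Soc. 136 (2008), 1087--1091.

\bibitem{Sh09} S. Shelah, \emph{Dependent first order theories, continued}, Israel J. Math. 173 (2009), 1--60.

\bibitem{Si11} P. Simon, \emph{On dp-minimal ordered structures}, J. Symbolic Logic 76 (2011), 448--460.

\bibitem{Si} P. Simon, \emph{A guide to NIP theories}, Lecture Notes in Logic 44, Cambridge University Press, 2015.

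\bibitem{St} A. Stonestrom, \emph{Some results on NIP groups and their Ellis groups}, preprint, 2026.

\bibitem{Wa} E. Walsberg, \emph{Externally definable quotients and NIP expansions of the real ordered additive group}, Trans. Amer. Math. Soc. 375 (2022); section numbers refer to arXiv:1910.10572.

\end{thebibliography}

\end{document}
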